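# Topological Levi-flat hypersurfaces in every compact complex manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact complex manifold of dimension $n\ge2$ is split into two Stein manifolds by a locally flat topological hypersurface. In $\mathbb{CP}^2$ the hypersurface can be a topologically standard $3$-sphere. It can be chosen to contain no holomorphic disc. Thus the foliation theorems for Levi-flat graphs, and the nonexistence theorems for Levi-flat hypersurfaces in projective space, both fail for topological hypersurfaces. For $n\ge3$ we determine exactly which smooth separating hypersurfaces are topologically isotopic to one with Stein complement.

## 1. Introduction

Call a closed subset of a complex manifold a *topological Levi-flat hypersurface* if it is a topological manifold of real codimension one and its complement is locally pseudoconvex. For a $C^2$ hypersurface this says that the Levi form vanishes. There are two basic questions.

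**Must such a hypersurface carry analytic structure?** It is foliated by complex hypersurfaces if it is locally a continuous graph. This is due to Shcherbina in $\mathbb C^2$ [S1, S2] and to Chirka in $\mathbb C^n$ [Ch]. Pawlaschyk and Shcherbina [PS] extended the result to graphs of higher codimension. Valnegri [Va] extended it to pseudoconcave subsets of continuous graphs and of $C^1$ submanifolds. Recent work on hulls and boundaries [NRS] also uses a graph hypothesis.

General pseudoconcave sets need not contain discs [We, HST], and Shcherbina [S1] gave two domains of holomorphy whose common boundary contains no analytic subset. I know of no earlier example in which such a boundary is shown to be a manifold.

**Which compact manifolds contain one?** For $n\ge3$ there is no Levi-flat hypersurface in $\mathbb{CP}^n$ that is real analytic (Lins Neto [LN]), smooth (Siu [Si]), or locally a Lipschitz graph (Cao and Shaw [CS]). Whether $\mathbb{CP}^2$ can be split into two Stein open sets along a Levi-flat $3$-manifold is a well-known problem; see [Sh]. The closest existence result I know is Gompf's [G3]. He splits $\mathbb{CP}^2$ into two Stein open sets along a *thick* region $I\times S^3$, and any compact complex surface along some $I\times M^3$.

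We answer both questions in the topological category.

**Theorem A.** *Let $X$ be a compact connected complex manifold of dimension $n\ge2$. Let a smooth closed hypersurface $M$ divide $X$ into two compact manifolds $W_-$ and $W_+$ with boundary $M$. Suppose that each has a handle decomposition with all indices at most $n$. Then there is a homeomorphism $h$ of $X$, isotopic to the identity, such that $Z=h(M)$ has the following properties.*

1. *Both sides of $Z$ are Stein manifolds.*
2. *Every holomorphic disc in $X$ with image in $Z$ is constant.*
3. *$Z$ has Hausdorff dimension $2n-1$.*

**Corollary B.** *Let $n\ge2$.*

1. *Every compact connected complex $n$-manifold, in particular $\mathbb{CP}^n$, is split into two Stein manifolds by a locally flat topological hypersurface.*
2. *In $\mathbb{CP}^2$ this hypersurface can be chosen ambiently isotopic to a round $3$-sphere.*
3. *$\mathbb C^n$ is split into two domains of holomorphy by a closed, locally flat topological hypersurface that contains no nonconstant holomorphic disc.*

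So in [S2, Ch, PS, Va] the graph or $C^1$ hypothesis cannot be replaced by local flatness.

**Corollary C.** *For $n\ge3$ the following are equivalent for a smooth splitting $X=W_-\cup_M W_+$.*

1. *$M$ is topologically ambiently isotopic to a hypersurface with Stein complement.*
2. *Both pairs $(W_\pm,M)$ are $(n-1)$-connected.*
3. *Both $W_\pm$ have handle decompositions with indices at most $n$.*

By Chirka's theorem, our hypersurfaces are nowhere continuous graphs. We do not settle the existence of a *smooth* or *foliated* Levi-flat hypersurface in $\mathbb{CP}^2$. Theorem A shows that a nonexistence proof must use more than the Stein property of the two sides and the topological type of the splitting.

**Idea of the proof.** Eliashberg's method makes both sides Stein, but leaves a thick slab $M\times I$ between them. Since $\dim M=2n-1$, we can split $M$ into two handlebodies $H_\pm$ with tiny handles of index at most $n-1$. Let the lower side grow upwards over $H_-$, and the upper side downwards over $H_+$. What remains is a folded slab with very short fibres. Each side has gained only tiny handles of index at most $n$, so a tiny perturbation makes it Stein again. We iterate, and the slab converges to a hypersurface.

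When $n=2$ the $2$-handles are obstructed. We refine them as the construction proceeds, using Gompf's Stein version of Freedman's towers [G3] and Bing's shrinking argument [Bi].

## 2. Attaching handles

Fix a smooth embedding $X\subset\mathbb R^L$. Distances are Euclidean unless stated otherwise, and $\|\cdot\|$ is the supremum norm. Let $\mathcal D$ be the group of diffeomorphisms of $X$ smoothly isotopic to the identity.

A *domain* is a compact smooth submanifold of codimension zero, possibly empty or disconnected. A *batch* is a finite family of pairwise disjoint handles. Corners are rounded without comment; the changes involved can be made arbitrarily $C^0$-small.

A *Stein domain* is a domain $A=\{\rho\le0\}$, where $\rho$ is strictly plurisubharmonic near $A$ and $0$ is a regular value. For Stein domains, write $A\prec A'$ if $A\subset\operatorname{int}A'$ and $\operatorname{int}A$ is Runge in $\operatorname{int}A'$. This relation is transitive. If $A_0\prec A_1\prec\cdots$, then $\bigcup A_k$ is Stein [St].

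We say that $g\in\mathcal D$ can be chosen *almost supported* in an open set $U$ if it can be chosen arbitrarily uniformly close to a diffeomorphism that has compact support in $U$ and preserves each component of $U$. This property passes to finite compositions $g_1g_2\cdots g_r$, by choosing the errors successively small.

Everything in this section holds for any complex structure $J$ on $X$. We use three facts from Eliashberg's theory [El]. In each, $D$ is a $k$-disc attached transversally from the outside to a Stein domain $A$.

**(E1)** If $1\le k\le n$ and $(k,n)\ne(2,2)$, a $C^0$-small isotopy through attached embedded discs makes $D$ totally real and $J$-orthogonal to $\partial A$. The latter means that $J(TD)\subset T\partial A$ along $\partial D$. See [FS, Lemma 3.1].

**(E2)** If $D$ is totally real and $J$-orthogonal to $\partial A$, there is a Stein domain $\tilde A\succ A$ obtained by adding to $A$ an arbitrarily thin collar and an arbitrarily thin handle with core $D$. See [CE, Chapter 8].

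**(E3)** Let $k=n=2$, let $D$ be oriented, and let $\partial D$ be Legendrian. Let $e(D)$ be the normal Euler number of $D$ relative to the contact framing. Let $c(D)$ be the Chern number of $TX|_D$ relative to the frame formed by the normal to $\partial A$ and the tangent to $\partial D$. The integers $(1+e\pm c)/2$ are the algebraic numbers of positive and negative complex points of $D$. If $(e,c)=(-1,0)$, the conclusion of (E1) holds. See [G2, §2] and [Fo, §§1–2].

**Lemma 1.** *Let $A'$ be obtained from a Stein domain $A$ by attaching a batch of handles of index at most $n$, or at most $1$ if $n=2$. Let $U$ be a neighbourhood of the handles. There is $g\in\mathcal D$, almost supported in $U$, such that $g(A')$ is a Stein domain and $A\prec g(A')$.*

*Proof.* Shrink each $0$-handle to a small coordinate ball. Apply (E1) to the other cores, and extend to an ambient isotopy that preserves $A$ and is supported in $U$. Now apply (E2). By uniqueness of tubular neighbourhoods, a diffeomorphism supported in $U$, followed by a push across the thin collar, carries the isotoped $A'$ onto $\tilde A$. ∎

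By (E3), the lemma also holds when $n=2$ for $2$-handles with $(e,c)=(-1,0)$.

### Refining 2-handles

Let $n=2$, and let $E=D^2\times D^2$ be a $2$-handle attached to a domain $S$ along $S^1\times D^2$. Its *core* is $D^2\times0$, its *cocore* is $0\times D^2$, and its *belt circle* is $0\times S^1$. We call the solid torus $D^2\times S^1$ its *trace*.

Add to the core either $m\ge1$ standard positive double points or $m$ standard torus summands, obtaining a surface $F\subset E$. Then $E$ is the union of a regular neighbourhood $T$ of $F\cup(S^1\times D^2)$ and a batch of $2$-handles attached to $T$. The new belt circles lie in the trace of $E$. They are obtained by taking $m$ parallel copies of the old belt circle and replacing each by its Whitehead double or its Bing double, respectively [G3, §2].

Replacing $S$ by $S\cup T$, and $E$ by the new handles, is called a *Whitehead refinement* or a *Bing refinement*. It does not change the union $S\cup E$.

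Up to isotopy, a Bing double is formed as follows. Cut the circle into two arcs at any two points, replace each arc by a thin loop running along it and back, and clasp the two loops near the cut points.

The next lemma is essentially Gompf's [G1, G3]. We include a proof because we need control of the support.

**Lemma 2.** *Let $n=2$. Let $\mathcal E$ be a batch of $2$-handles attached to a Stein domain $S$, and let $U$ be a neighbourhood of these handles. For either kind of refinement, there are a refinement $(S',\mathcal E')$ of that kind and $g\in\mathcal D$, almost supported in $U$, such that $g(S')$ is a Stein domain and $S\prec g(S')$. In the Whitehead case, the attaching circles of $\mathcal E$ are null-homotopic in $U\cap g(S')$.*

*Proof.* Consider one handle, with core $D$. After a small isotopy, $\partial D$ is Legendrian. In $m$ disjoint small coordinate balls near $D$, place unknotted tori, or Whitney spheres with one positive double point.

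A regular neighbourhood of each of these surfaces is a $1$-handlebody $Y_i$ together with one $2$-handle, with core $D_i$. Abstractly it is a Stein handlebody with $c_1=0$ and torsion-free cohomology. Indeed, the $2$-handle is $0$-framed and is attached along the Borromean or positive Whitehead curve, which has a Legendrian representative with $tb=1$ and rotation number $0$ [G1]. By [G2, Theorem 2.1], an isotopy inside the ball makes it a holomorphically embedded Stein handlebody. Thus $Y_i$ is a Stein domain and $(e(D_i),c(D_i))=(-1,0)$.

Join each $Y_i$ to $S$ by a $1$-handle in $U$ missing the discs, and apply Lemma 1. Away from these $1$-handles the boundary only moves across a thin collar, so the attached discs persist with the same invariants. Form the band sum $D'$ of $D$ with all the $D_i$, using Legendrian connected sums along arcs that run once over the new $1$-handles.

Topologically, we have built the usual handle decomposition of $S\cup T$, whose only $2$-handle has core $D'$. Any twisting of a band can be undone by rotating the ball at its end.

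Legendrian connected sum adds rotation numbers and satisfies $tb=tb_1+tb_2+1$ [EH]. Since $e$ is the handle framing minus $tb$,
$$e(D')=e(D)-2m,\qquad c(D')=c(D).$$
A Legendrian stabilization changes $(e,c)$ to $(e+1,c\pm1)$, with either sign available. As $1+e+c$ is even, for large $m$ we can reach $(-1,0)$. Now apply Lemma 1 to the $2$-handle. All the diffeomorphisms used are almost supported in $U$.

In the Whitehead case, $\partial D_i$ is null-homotopic in $Y_i$. Hence $\partial D$ is homotopic in $U\cap g(S')$ to $\partial D'$, which bounds $D'$. ∎

## 3. Folding a slab

Choose the embedding $X\subset\mathbb R^{L-1}\times\mathbb R_t$ so that
$$W_\pm=X\cap\{\pm t\ge0\},\qquad X\cap\{|t|\le1\}=M\times[-1,1].$$
For $0<\delta<1$ put $W^\delta=X\cap\{|t|\ge\delta\}$.

**Lemma 3.** *Let $0<\eta<1-\delta$. There are $0<\delta'<\min(\delta,\eta)$, disjoint domains $H_\pm\subset M$, and $\psi\in\mathcal D$ supported in $M\times(-\delta-\eta,\delta+\eta)$, with the following properties.*

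1. *$\psi$ changes the $M$-coordinate by less than $\eta$.*
2. *Each arc $\psi(\{x\}\times[-\delta',\delta'])$ has diameter less than $\eta$.*
3. *$\psi(W^{\delta'})$ is obtained from $W^\delta$ by attaching $2n$ successive batches of handles of index at most $n$ and diameter less than $\eta$. The handles of index $n$ form the last batch. The handles meet $W^\delta$ only in $(H_-\times\{-\delta\})\cup(H_+\times\{\delta\})$.*
4. *If $n=2$, any link in $M$ can be moved off $H_-$, or off $H_+$, by an ambient isotopy moving points less than $\eta$.*

*Proof.* Take $0<\tau\ll\min(\delta,\eta)$ and $0<\delta'<\tau$. A fine smooth triangulation gives a handle decomposition of $M$ with handles of diameter less than $\tau$, in which handles of equal index are disjoint. Let $\Sigma$ be the boundary of the union of the handles of index at most $n-1$. The remaining handles, turned upside down, also have index at most $n-1$, because $\dim M=2n-1$.

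Choose a very thin bicollar $\Sigma\times[-2,2]$, with coordinate $s$ and with fibres of diameter less than $\tau$. Removing $\Sigma\times(-1,1)$ from $M$ leaves two domains $H_-$ and $H_+$. Each is built from handles of index at most $n-1$ and diameter less than $\tau$.

In the $(s,t)$-plane consider the bent rectangle
$$R=\big([-2,1]\times[\delta-\tau,\delta]\big)\ \cup\ \big([-1,1]\times[-\delta,\delta]\big)\ \cup\ \big([-1,2]\times[-\delta,-\delta+\tau]\big).$$
Fibre $R$ by cross arcs that are vertical in the two arms, horizontal in the middle column, and turn within distance $2\tau$ of its top and bottom. On each cross arc, $t$ varies by at most $2\tau$.

Bend the strip $[-2,2]\times[-\delta',\delta']$ onto $R$, sending vertical segments to cross arcs, by an isotopy of $[-2,2]\times\mathbb R$ supported in $\{|t|<\delta+\eta\}$. Arrange that near $s=\pm2$ the isotopy preserves $s$ and is independent of $s$. Take its product with $\mathrm{id}_\Sigma$, and extend over the rest of $M$ by the two resulting isotopies of the $t$-axis. This defines $\psi$, and (1) and (2) hold. Moreover,
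$$\psi(W^{\delta'})=W^\delta\ \cup\ \big(H_-\times[-\delta,\delta-\tau]\big)\ \cup\ \big(H_+\times[-\delta+\tau,\delta]\big).$$

Divide $[-\delta,\delta-\tau]$ into consecutive intervals $I_1,\dots,I_{2m}$ of length less than $\tau$, starting at $-\delta$. Let $b$ run through the handles of $H_-$. First attach the products $b\times I_j$ with $j$ even, in order of index. These have index $\operatorname{ind}b$. Then attach those with $j$ odd, again in order of index. These have index $\operatorname{ind}b+1$. Treat $H_+$ simultaneously, starting at $t=\delta$. This proves (3).

When $n=2$, the domains $H_\pm$ have only $0$- and $1$-handles. By general position, push the link off the $0$-handles and then off the $1$-handles, by isotopies supported near those handles. This proves (4). ∎

## 4. The inductive step

A *configuration* consists of $\Phi\in\mathcal D$, a number $0<\delta<1$, and a decomposition
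$$W^\delta=S\cup\bigcup_{E\in\mathcal E}E$$
such that $\Phi(S)$ is a Stein domain. Here $\mathcal E$ is a batch of $2$-handles attached to $S$, called *caps*. Their traces lie in $M\times\{\pm\delta\}$. If $n\ge3$ we require $\mathcal E=\varnothing$. The segments $\{x\}\times[-\delta,\delta]$ are called *fibres*.

A *control map* is a continuous map $p:X\to\mathbb R^L$ that is the identity on $M\times[-\delta,\delta]$, and on all of $X$ if $n\ge3$. It defines a metric
$$d(x,y)=|\Phi(x)-\Phi(y)|+|p(x)-p(y)|.$$
The *mesh* is the largest $d$-diameter of a fibre or a cap.

To exclude discs we use countably many compact families of them. Let $z$ be a holomorphic chart whose image contains the cube $\{|\operatorname{Re}z_j|,|\operatorname{Im}z_j|\le2\}$, and let $m\ge1$. The associated *test family* consists of the holomorphic maps
$$f:\mathbb D\to\{|z_1|,\dots,|z_n|\le1\},\qquad |(z_j\circ f)'(0)|\ge1/m\quad\text{for all }j.$$
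It is compact by Montel's theorem. Composing a finite atlas with rational affine maps gives countably many test families such that the image of every nonconstant holomorphic disc contains the image of a member of one of them.

Write $\mathcal H^s_\infty$ for $s$-dimensional Hausdorff content. Below, $C$ denotes constants that depend only on $n$.

**Proposition 4.** *Suppose given a configuration $(\Phi,\delta,S,\mathcal E)$ with control map $p$ and mesh less than $\varepsilon$. Let $\varepsilon'>0$, let $s>2n-1$, and let $\mathcal F$ be a test family. Then there is a configuration $(\Phi',\delta',S',\mathcal E')$ with control map $p'$ and mesh less than $\varepsilon'$ such that:*

- (a) *$\Phi(S)\prec\Phi'(S')$.*
- (b) *$\|\Phi'-\Phi\|\le C\varepsilon$ and $\|p'\Phi'^{-1}-p\Phi^{-1}\|\le C\varepsilon$.*
- (c) *The set $N'=X\setminus\operatorname{int}\Phi'(S')$ satisfies $\mathcal H^s_\infty(N')<\varepsilon'$ and contains the image of no member of $\mathcal F$.*
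- (d) *$\Phi|_S$ extends to a continuous map $r:W^\delta\to\Phi'(S')$ with $|r-\Phi|\le\varepsilon$.*

*Proof.* The metric $d$ stays fixed throughout. We repeatedly precompose the current map with diffeomorphisms. Lemmas 1 and 2 are always applied to the complex structure pulled back by the current map. At each step the Stein domain in $X$ either stays the same or increases for $\prec$.

Choose disjoint connected neighbourhoods $U_E$ of the original caps, of $d$-diameter less than $\varepsilon$, and let $U$ be their union. Let $\sigma>0$ be small compared with $\varepsilon'$. Steps 1 and 3 are omitted if $n\ge3$.

**Step 1: killing the attaching circles.** Apply the Whitehead case of Lemma 2. The diffeomorphism used moves points by at most $2\varepsilon$ in $d$. The image under $\Phi$ of the attaching circle of an original cap $E$ now bounds a singular disc that lies both in $\Phi(U_E)$ and in the new Stein domain. Hence $\Phi|_S$ extends over $E$ with values in that intersection. This gives (d).

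**Step 2: removing discs and reducing Hausdorff content.** Let $\Phi_1$ and $S_1$ be the current map and domain, and put $N=X\setminus\operatorname{int}\Phi_1(S_1)$. Cover $X$ by finitely many closed cubes $Q_1,\dots,Q_a$ in holomorphic charts, where $Q_1$ is the cube belonging to $\mathcal F$. Write each open set
$$(\operatorname{int}Q_i\cap\operatorname{int}N)\setminus\bigcup_{j<i}Q_j$$
as a countable union of closed dyadic cubes of the $i$-th chart with disjoint interiors. Take them so small that their preimages under $\Phi_1$ have $d$-diameter less than $\varepsilon$. Let $Y$ be $N$ minus the interiors of all these cubes.

The compact set $Y$ lies in countably many smooth hypersurfaces, so $\mathcal H^s_\infty(Y)=0$. Inside $\operatorname{int}Q_1$, it lies in the union of $\partial N$ and countably many hyperplanes $\operatorname{Re}z_j=\text{const}$ or $\operatorname{Im}z_j=\text{const}$. For $f\in\mathcal F$, each of these hypersurfaces has closed, nowhere dense preimage in $\mathbb D$. For $\partial N$ this follows from strict pseudoconvexity, and for the hyperplanes from the open mapping theorem. By Baire's theorem, $f(\mathbb D)\not\subset Y$.

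Exhaust each open cube by smooth strongly convex bodies. By compactness of $Y$ and $\mathcal F$, there are finitely many such bodies, in distinct cubes, whose removal from $N$ leaves a set with both properties in (c). Let $B_1,\dots,B_l$ be their preimages under $\Phi_1$. We now absorb these bodies into the Stein domain.

Every point outside $S_1$ lies in a fibre or a cap, and the current caps lie inside the original ones. So every such point is joined to $S_1$ by a path of $d$-diameter less than $2\varepsilon$. By general position, choose disjoint arcs of this kind from an interior point of each $B_i$ to $\partial S_1$. Expand a tiny ball about that point onto $B_i$, by a diffeomorphism supported near $B_i$. This gives disjoint arcs of $d$-diameter at most $C\varepsilon$ that join the $B_i$ to $S_1$ and otherwise miss all the bodies. Thicken them to $1$-handles $L_i$.

The sets $L_i\cup B_i$ are disjoint fingers attached to $S_1$. Hence there is $\theta\in\mathcal D$, supported in disjoint neighbourhoods of the fingers, with
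$$\theta(S_1)=S_1\cup\bigcup_i(L_i\cup B_i).$$
Apply Lemma 1 to the Stein domain $S_1\cup\bigcup B_i$ and the handles $L_i$, obtaining $g$. Replace $\Phi_1$ by $\Phi_1g\theta$, keeping $S_1$ and the caps. Both $g$ and $\theta$ move points by at most $C\varepsilon$ in $d$. Now (c) holds, and it persists in the later steps.

**Step 3: shrinking the caps.** If $\kappa\in\mathcal D$ preserves $W^\delta$, we may apply $\kappa$ to the domain and the caps, and precompose the current map with $\kappa^{-1}$. This does not change the Stein domain in $X$. Call it *relabelling*. By relabelling with support in $U$, we can make a cap an arbitrarily thin neighbourhood of its cocore. After a refinement, we can also realize any isotopy of the new belt circles inside the trace of their parent cap.

We first make the traces small, by Bing's argument [Bi]. Thin the caps so that the meridian discs of their traces have diameter less than $\sigma/3$. On each trace $D^2\times S^1$ put $u=\lambda\cos\vartheta$, where $\vartheta$ is the angle on $S^1$. Choose the non-integer $\lambda$ so large that any connected subset meeting at most one integer level of $u$ has diameter less than $\sigma$. Keep these functions fixed.

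A closed curve transverse to the integer levels determines a cyclic word, which lists the levels it crosses. Call the curve *unimodal* if this word is a nondecreasing string followed by a nonincreasing string. Its *width* is the number of distinct levels in the word. The present belt circles are unimodal.

Suppose a belt circle is unimodal of width $w\ge2$, with extreme levels $a<b$. Apply the Bing case of Lemma 2 to its cap. Place the parallel copies so close to the circle that they have the same word. Cut each copy just after the block of $a$'s and just after the block of $b$'s. One arc has a nondecreasing word without $a$. The other has a nonincreasing word without $b$. Position the Bing double along these two arcs. Each component runs along a monotone word and back, so it is unimodal of width at most $w-1$.

After finitely many rounds all widths are at most one. After thinning again, all traces have diameter less than $\sigma$.

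Next we make the images of the caps small. Precompose with a diffeomorphism that is supported in $U$, preserves the current domain, and has the form $(x,y)\mapsto(x,\mu y)$ on each cap $D^2\times D^2$. For small $\mu$, the image of $b\times D^2$ then has diameter less than $\sigma$ whenever $b\subset D^2$ is sufficiently small.

A fine grid decomposes $D^2$, relative to its boundary, into such small handles $b$. The products $b\times D^2$ are handles of the same index. Absorb those of index $0$ and $1$ into the domain by two applications of Lemma 1. Each application changes the current map by less than $\sigma$. Those of index $2$ are the new caps. Their traces lie in the previous traces, and their images have diameter at most $C\sigma$.

The composite of all the diffeomorphisms in Step 3 is almost supported in $U$. We may therefore assume that it moves points by at most $2\varepsilon$ in $d$. All caps still lie inside the original caps.

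**Step 4: folding.** Let $\Phi_2$ be the current map. Choose $0<\eta<\min(\sigma,1-\delta)$ such that
$$|x-y|\le\eta\quad\Longrightarrow\quad d(x,y)<\varepsilon\ \text{ and }\ |\Phi_2(x)-\Phi_2(y)|<\sigma.\tag{$*$}$$
Take $\delta'$, $H_\pm$ and $\psi$ from Lemma 3. A point in the support of $\psi$ is joined to its image by a segment of one fibre and at most three steps of length at most $\eta$. So $d(\psi(x),x)\le4\varepsilon$.

If $n=2$, relabel twice. First move the belt circles off $H_\pm\times\{\pm\delta\}$, using Lemma 3(4) on each side. Then thin the caps until their traces miss these sets. Let $\kappa$ be the composite relabelling map. If $n\ge3$, put $\kappa=\mathrm{id}$.

By $(*)$ and Step 3, $\kappa$ moves points by at most $C\varepsilon$ in $d$, and $\|\Phi_2\kappa^{-1}-\Phi_2\|\le C\sigma$. Each cap $E$ now satisfies
$$\operatorname{diam}_dE\le C\varepsilon,\qquad \operatorname{diam}\Phi_2(E)\le C\sigma,\qquad \operatorname{diam}(\text{trace of }E)\le C\sigma.\tag{$**$}$$

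The handles of Lemma 3(3) are disjoint from the caps. Attach them all to the current domain, except that when $n=2$ the last batch is instead added to the list of caps. These new caps also satisfy $(**)$. We obtain a decomposition
$$\psi(W^{\delta'})=\tilde S\cup\bigcup_{E\in\tilde{\mathcal E}}E.$$
Applying Lemma 1 batch by batch gives $g\in\mathcal D$ such that $\Phi_2\kappa^{-1}g(\tilde S)$ is a Stein domain. The map $g$ is a composite of at most $2n$ diffeomorphisms, each moving points less than $\eta$. Put
$$\Phi'=\Phi_2\kappa^{-1}g\psi,\qquad S'=\psi^{-1}(\tilde S),\qquad\mathcal E'=\psi^{-1}(\tilde{\mathcal E}).$$
This is a configuration, and (a) holds.

By $(*)$ we have $\|\Phi_2\kappa^{-1}g-\Phi_2\|\le C\sigma$. So by Lemma 3(2) and $(**)$, the images under $\Phi'$ of all new fibres and caps have diameter at most $C\sigma$. Each new trace lies in a single level $t=\pm\delta'$, so it has diameter at most $C\sigma$ by Lemma 3(1). Each new cap has $d$-diameter at most $C\varepsilon$.

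**Step 5: the control map.** If $n\ge3$, put $p'=\mathrm{id}$. If $n=2$, put $p'=\mathrm{id}$ on $M\times[-\delta',\delta']$. On a new cap, let $p'$ be $p$ followed by the nearest-point projection onto the convex hull of the trace of that cap. The two definitions agree on the traces, where $p$ is the identity.

Where $p'$ has been defined, $|p'-p|\le C\varepsilon$, since the caps have $d$-diameter at most $C\varepsilon$. Extend $p'-p$ to $X$ with the same bound, by Tietze's theorem. All new fibres and caps have $p'$-images of diameter at most $C\sigma$. Hence the new mesh is at most $C\sigma$, which is less than $\varepsilon'$.

Finally, $\Phi'=\Phi G$, where $G$ is a composite of at most $C$ diffeomorphisms, each moving points by at most $C\varepsilon$ in $d$. Here all of Step 3 counts as one diffeomorphism. Thus $d(G(x),x)\le C\varepsilon$. This gives $\|\Phi'-\Phi\|\le C\varepsilon$ and
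$$\|p'\Phi'^{-1}-p\Phi^{-1}\|=\|p'-pG\|\le\|p'-p\|+\|p-pG\|\le C\varepsilon,$$
which is (b). ∎

## 5. Proof of Theorem A

The handles of $W_\pm$ have index at most $2n-2$, so each component of $W_\pm$ has connected boundary. Since $X$ is connected, $M$, $W_-$ and $W_+$ are all connected.

### The limit

The domain $W^{1/2}$ is diffeomorphic to $W_-\sqcup W_+$. Starting from the empty set, apply Lemma 1 to its handles in order of index. When $n=2$, leave the $2$-handles as caps. This gives a configuration with control map $p_0=\mathrm{id}$ and mesh less than some $\varepsilon_0$.

Apply Proposition 4 repeatedly, obtaining configurations $(\Phi_k,\delta_k,S_k,\mathcal E_k)$ with control maps $p_k$ and mesh less than $\varepsilon_k=2^{-k}\varepsilon_0$. Use each of the countably many test families at some stage, and each exponent $s=2n-1+1/j$ at infinitely many stages.

By (b), the maps $\Phi_k$ and $p_k\Phi_k^{-1}$ converge uniformly to continuous maps $\Phi$ and $q$. Since $p_k$ is the identity on $M$, we have $q\Phi=\mathrm{id}$ on $M$. So $\Phi|_M$ is an embedding. Put $Z=\Phi(M)$.

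The compact sets $N_k=X\setminus\operatorname{int}\Phi_k(S_k)$ decrease. Each contains $\Phi_k(M)$ and lies within distance $2\varepsilon_k$ of it. Therefore
$$Z=\bigcap_kN_k,\qquad X\setminus Z=\bigcup_k\Phi_k(S_k).$$
By (a), $X\setminus Z$ is Stein. By (c), $Z$ contains no nonconstant holomorphic disc and has Hausdorff dimension at most $2n-1$. Equality holds because its topological dimension is $2n-1$.

If $n\ge3$, then $q\Phi=\mathrm{id}$ on all of $X$. So $\Phi$ is injective, and it is surjective as a uniform limit of surjections. The homeomorphism group of $X$ is locally contractible [EK], so $\Phi$ is isotopic to $\Phi_k$ for large $k$, and hence to the identity. Taking $h=\Phi$ proves the theorem in this case.

When $n=2$, the map $\Phi$ need not be injective away from $M$. It remains to find $h$.

### The case $n=2$: local flatness

We use two theorems of Quinn.

**(Q1)** A closed $3$-manifold $Z$ topologically embedded in a $4$-manifold is locally flat if its complement is locally $1$-connected at $Z$. This means that every neighbourhood $V$ of a point of $Z$ contains a neighbourhood $B$ of that point such that loops in $B\setminus Z$ are null-homotopic in $V\setminus Z$ [FQ, Theorem 9.3A].

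**(Q2)** A cell-like map between closed topological $4$-manifolds is a uniform limit of homeomorphisms [Qu, Corollary 2.6.2].

Let $x\in M$, and let $V$ be an open neighbourhood of $\Phi(x)$. Choose a closed $3$-cell neighbourhood $Q$ of $x$ in $M$ with $\Phi(Q)\subset V$. Choose a closed ball $B\subset V$ about $\Phi(x)$ that misses $\Phi(\overline{M\setminus Q})$.

Let $\gamma$ be a loop in $B\setminus Z$, and let $f:D^2\to B$ fill it. For large $k$:

- $\gamma\subset\Phi_k(S_k)$;
- $B\cap\Phi_k(M)\subset\Phi_k(Q)$;
- the $2\varepsilon_k$-neighbourhood of $B\cup\Phi_k(Q)$ in $X$ lies in $V$.

Say $\gamma\subset\Phi_k(W_-)$. The closed set $P=f^{-1}(\Phi_k(W_+))$ misses $\partial D^2$, and $f$ maps its frontier into the cell $\Phi_k(Q)$. By Tietze's theorem, redefine $f$ on $P$ to take values in that cell. Now $f$ maps into $\Phi_k(W_-)$.

Push $f$ along the images of the fibres into $\Phi_k(W^{\delta_k})$. Then compose with $r_k\Phi_k^{-1}$, where $r_k$ is given by Proposition 4(d). Each operation fixes $\gamma$ and moves points by at most $\varepsilon_k$. The result is a null-homotopy of $\gamma$ in $V\cap\Phi_{k+1}(S_{k+1})\subset V\setminus Z$. By (Q1), $Z$ is locally flat.

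### The case $n=2$: the ambient isotopy

As a uniform limit of homeomorphisms of a closed manifold, $\Phi$ is cell-like [Da, §17]. In particular its point preimages are connected. Hence the compact sets $X_\pm=\Phi(W_\pm)$ cover $X$ and meet exactly in $Z$. Neither equals $Z$, because $W_\pm$ does not retract onto its boundary. So the connected, locally flat hypersurface $Z$ separates $X$. It is therefore bicollared [Br], and $X_\pm$ are the closures of its two sides.

Each restriction $\Phi:W_\pm\to X_\pm$ is cell-like. Over a point outside $Z$, the preimage is unchanged. For $z\in Z$, the set $\Phi^{-1}(z)$ meets $M$ in one point, so $\Phi^{-1}(z)\cap W_\pm$ is a retract of $\Phi^{-1}(z)$.

Choose thin closed bicollars of $M$ and $Z$. Identify the closures of their complementary pieces with $W_\pm$ and $X_\pm$ by homeomorphisms close to the identity. Define $\hat\Phi:X\to X$ to be $\Phi|_M\times\mathrm{id}$ between the bicollars, and $\Phi|_{W_\pm}$ on the complementary pieces. Then $\hat\Phi$ is cell-like, is as close to $\Phi$ as we wish, and is a homeomorphism over the open bicollar of $Z$.

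By (Q2), approximate $\hat\Phi$ by a homeomorphism $h_0$. On the open bicollar of $Z$, the map $h_0\hat\Phi^{-1}$ is an open embedding arbitrarily close to the inclusion. By the Edwards–Kirby deformation theorem [EK, Theorem 5.1], its restriction to $Z$ extends to a homeomorphism $\beta$ of $X$ close to the identity.

Put $h=\beta^{-1}h_0$. Then $h|_M=\Phi|_M$, so $h(M)=Z$. Also $h$ is as close to $\Phi$ as we wish. So for large $k$ the map $h\Phi_k^{-1}$ is close to the identity, and hence isotopic to it [EK]. Thus $h$ is isotopic to the identity. This completes the proof of Theorem A. ∎

## 6. Proofs of the corollaries

*Corollary B.* For (1), take a self-indexing Morse function on $X$, and let $M$ be its level $n+\frac12$. The lower side has handles of index at most $n$. The upper side, turned upside down, has handles of index at most $n-1$. Apply Theorem A.

For (2), the closed complement of a round ball in $\mathbb{CP}^2$ consists of one $0$-handle and one $2$-handle.

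For (3), intersect the splitting of $\mathbb{CP}^n$ given by Theorem A with an affine chart. Removing a complex hypersurface from a connected Stein manifold leaves a connected Stein manifold. ∎

*Corollary C.* Theorem A gives (3)⇒(1).

Assume (1). Then $\operatorname{int}W_\pm$ is homeomorphic to a Stein manifold, which has a Morse exhaustion $\rho$ with indices at most $n$. Choose a regular value $c$ such that $\{\rho>c\}$ lies in a collar of $M$. Represent a relative homotopy class of $(W_\pm,M)$ of dimension $j\le n-1$ by a disc in $\operatorname{int}W_\pm$ whose boundary lies so far out in the collar that $\rho>c$ on it. Since $j+n<2n$, a generic such disc misses the descending manifolds of the critical points below $c$. The gradient flow then pushes it into $\{\rho>c\}$, so the class is trivial. This proves (2).

Assume (2). Since $n-1\le\dim W_\pm-4$, Wall's theorem on geometrical connectivity [Wa] gives a handle decomposition of $W_\pm$ relative to $M$ with no handles of index at most $n-1$. Turning it upside down gives (3). ∎
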